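\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\ga}{\mathfrak a}
\newcommand{\CE}{\mathcal E}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[The Robin gap in narrow convex domains]
{On the fundamental gap of the Robin Laplacian in narrow convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Robin fundamental gap conjecture asserts that, among convex domains of diameter $D$, the gap $\lambda_2-\lambda_1$ is smallest for a segment with the same Robin parameter $\al$. We show that it is false for every $0<\al<\infty$ in every dimension $d\ge2$, and we find what replaces it.

In the plane, one has to compare with the segment whose parameter is $\pi\al/4$. We prove this sharp bound for all convex domains when $\al D$ is large, and for all sufficiently narrow ones when $\al D>0$ is arbitrary. It has a remainder quadratic in the width, which gives the optimal quantitative form of the planar Andrews--Clutterbuck inequality. For all $\al$ the planar gap is at least $c/D^2$. For $d\ge3$ there is no lower bound at all, and any finite number of gaps can be prescribed.
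\end{abstract}

\maketitle

\section{Introduction}\label{intro}
Friedlander and Solomyak \cite{FS1,FS2} described the low eigenvalues of the Dirichlet Laplacian in a narrow strip $\{0<y<\e h(x)\}$ by means of a Schr\"odinger operator on the line. In their setting $h$ has a single maximum, the eigenfunctions concentrate near it, and the choice between the Dirichlet and Neumann conditions at the ends is immaterial. Here we study the opposite situation, in which the ends and the boundary condition decide the answer. It arises in the problem of the fundamental gap, whose extremal domains are narrow strips.

Let $\Om\subset\R^d$ be a convex domain of diameter $D$. Denote by $\Gamma(\Om,\al)$ the difference of the two lowest eigenvalues of $-\Delta$ under the condition $\p_{\mathbf n}u+\al u=0$, and by $\gamma(\al,D)$ the same quantity for a segment of length $D$. The inequality
\begin{equation}\label{conj}
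\Gamma(\Om,\al)\ge\gamma(\al,D)
\end{equation}
was proved by Payne and Weinberger \cite{PW} for $\al=0$, and by Andrews and Clutterbuck \cite{AC} for $\al=\infty$. Andrews, Clutterbuck and Hauer \cite{ACH1} conjectured it for all $\al>0$; see also \cite{Lau}. They showed that the Robin ground state need not be log-concave, so that the method of \cite{AC} does not apply. The conjecture holds for boxes \cite{Lau} and has a one-dimensional version with convex potentials \cite{ACH2,AK}. Its analogue for $\al<0$ is false \cite{Ki}. To our knowledge, for $0<\al<\infty$ even a bound $\Gamma\ge c/D^2$ has been open.

We prove that \eqref{conj} fails for all $0<\al<\infty$ and $d\ge2$, and that the true picture depends on the dimension.

For $d=2$ a narrow stadium has a smaller gap than a narrow rectangle, because a semicircular end acts as a Robin condition with parameter $\pi\al/4$. Our main result, theorem \ref{main}, says that the stadium is optimal:
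\[
\inf_{\Om}\Gamma(\Om,\al)=\gamma(\pi\al/4,D)\qquad\text{if }\al D\ge A,
\]
where $A$ is an absolute constant. The theorem also contains a remainder $cw^2/D^4$, where $w$ is the width. This is new already for the Dirichlet problem, where the best remainder known to us is $cw^6/D^8$, due to Amato, Bucur and Fragal\`a \cite{ABF}. For the other values of $\al D$ we prove the sharp bound only for narrow domains, and we do not know whether it holds for the remaining ones. For all convex planar domains and all $\al$, theorem \ref{size} determines the gap up to absolute factors.

For $d\ge3$ an arbitrary Schr\"odinger operator on a segment is a limit of Robin Laplacians on convex rods (theorem \ref{univ}). Consequently the infimum of the gap is zero. This also disproves, for $d\ge3$, the conjecture of Smits \cite{Sm,Lau} that the gap of a convex domain increases with $\al$.

Several ideas are borrowed. The reduction of dimension follows \cite{FS1,FS2}, and the length $L$ below is the Robin analogue of the one introduced by Jerison \cite{J}. The differential inequality for sectional norms in section \ref{comp} goes back to Carleman, and the sign argument in lemma \ref{oned} is Lavine's \cite{La}. The number $\pi/4$ comes from the Cheeger problem for a strip, cf.\ \cite{KP}. Prescribing eigenvalues by a degree argument is an idea of Colin de Verdi\`ere \cite{CdV}.

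\section{The planar case: setting and main results}\label{set}
\subsection{Preliminaries}
All functions are real. The eigenvalues $\lambda_1<\lambda_2\le\dots$ are those of the form
\[
\ga_\Om[u]=\int_\Om|\nabla u|^2+\al\int_{\p\Om}u^2,\qquad u\in H^1(\Om).
\]
The value $\al=\infty$ means the Dirichlet condition. It is reached by a limit, so in the proofs $0<\al<\infty$.

The eigenvalues $\sigma_j$ of a segment of length $l$ with parameter $\beta=1/b$ solve $l\sqrt\sigma+2\arctan(b\sqrt\sigma)=j\pi$. Hence
\[
-\p_l\sigma=\frac{2\sigma}{l+2b/(1+b^2\sigma)},\qquad
-\p_b\sigma=\frac{4\sigma}{l(1+b^2\sigma)+2b}.
\]
Both expressions strictly increase with $\sigma$. So $\gamma$ is smooth in $(b,l)$ up to $b=0$, and
\begin{equation}\label{gam}
\p_l\gamma<0,\qquad \p_b\gamma<0,\qquad \gamma\ge\pi^2/l^2 .
\end{equation}

Let $\mu(r,a)$ be the first eigenvalue of $(-r,r)$ with parameter $a$. It is also the first eigenvalue of $(0,r)$ with the Neumann condition at $0$. We have
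\[
\mu(r,a)=r^{-2}K(ar),\qquad K(t)=\kappa^2,\quad \kappa\tan\kappa=t,\quad0\le\kappa<\pi/2 .
\]
The function $K$ is increasing and concave, and $K(0)=0$. Therefore $\mu\le-r\p_r\mu\le2\mu$. The identity $r=\int_0^a(s^2+\mu)^{-1}ds$ shows that $\mu$ is convex in $r$. Finally,
\begin{equation}\label{xi}
\frac1{K(t)}-\frac1t=\sum_{j\ge1}\frac2{\pi^2j^2-K(t)}\quad\text{increases from }\frac13\text{ to }\frac4{\pi^2}.
\end{equation}

Now let $\Om\subset\R^2$ be bounded and convex, of minimal width $w=2R$. The two sides of a narrowest strip containing $\Om$ are joined by a perpendicular chord of $\overline\Om$. So in suitable coordinates
\[
\Om=\{0<x<l,\ -h_-(x)<y<h_+(x)\},
\]
where $h_\pm$ are concave, $h_\pm\le R$, and $h_\pm(x_*)=R$ at a common point $x_*\in[0,l]$. Note that $l^2\le D^2\le l^2+w^2$. Put
\[
r=\tfrac12(h_++h_-),\qquad k^2=\mu(R,\al),\qquad V(x)=\mu(r(x),\al)-k^2 .
\]
The effective potential $V$ is convex, $V(x_*)=0$, and
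\begin{equation}\label{V}
k^2\Bigl(\frac Rr-1\Bigr)\le V\le k^2\Bigl(\frac{R^2}{r^2}-1\Bigr),\qquad
kR<\frac\pi2,\qquad \frac1{k^2}\le\frac R\al+R^2 .
\end{equation}
Let $L$ be the largest number such that $V\le L^{-2}$ on an interval of length $L$.

We shall often factor out the transverse ground state. Let a Lipschitz domain $G$ lie in a strip $|y-\bar h(x)|<\bar r(x)$, and put
\[
s=\frac{y-\bar h}{\bar r},\qquad\kappa=\sqrt{K(\al\bar r)},\qquad
\Psi=\cos\kappa s,\qquad\tau=\frac{\tan\kappa s}{\tan\kappa}.
\]
Then $|\tau|\le|s|$, and integration by parts in $y$ gives
\begin{equation}\label{gs}
\ga_G[u]-\int_G\mu(\bar r,\al)u^2=
\int_G\Bigl(u_x^2+\Psi^2\bigl((u/\Psi)_y\bigr)^2\Bigr)+\al\int_{\p G}(1-\tau n_y)u^2 ,
\end{equation}
where $(n_x,n_y)$ is the outer normal.

\subsection{Lower bounds for the gap}
\begin{thm}\label{main}
For bounded convex domains $\Om\subset\R^2$ consider the inequality
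\begin{equation}\label{sharp}
\Gamma(\Om,\al)\ge\gamma\Bigl(\frac{\pi\al}4,D\Bigr)+c\,\frac{w^2}{D^4}.
\end{equation}

1) There are absolute constants $A,c>0$ such that \eqref{sharp} holds whenever $A\le\al D\le\infty$.

2) For every $a>0$ there is $c=c(a)>0$ such that \eqref{sharp} holds whenever $\al D\ge a$ and $w\le cD$.

3) Let $0<\al<\infty$, and let $S_R$ be the $R$-neighborhood of a segment of length $D-2R$. Then, as $R\to0$,
\[
\Gamma(S_R,\al)\to\gamma(\pi\al/4,D)<\gamma(\al,D).
\]
\end{thm}

For $\al=\infty$ we obtain $\lambda_2-\lambda_1\ge3\pi^2/D^2+cw^2/D^4$. The exponent $2$ is optimal, since the gap of a rectangle equals $3\pi^2/(D^2-w^2)$.

\begin{thm}\label{size}
There are absolute constants $c,C>0$ such that, for all bounded convex $\Om\subset\R^2$ and all $0<\al<\infty$,
\[
cD^{-2}\le cL^{-2}\le\Gamma(\Om,\al)\le CL^{-2}.
\]
\end{thm}

The constants in these theorems come from compactness and are not explicit. We use the following known facts.

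({\it i}) If $q$ is continuous and convex on $[0,l]$ and $0\le\beta\le\infty$, then the gap of $-d^2/dx^2+q$ with parameter $\beta$ at both ends is at least $\gamma(\beta,l)$. Equality holds only for constant $q$. See \cite{La,ACH2,AK}.

({\it ii}) For every bounded convex planar domain, $\Gamma(\Om,\infty)>3\pi^2/D^2$ \cite{ABF}.

({\it iii}) The eigenvalues are jointly continuous in $\al\in[0,\infty]$ and in the bounded convex domain, for Hausdorff convergence to a limit with non-empty interior. This is a standard consequence of the uniform embedding and trace theorems.

Section \ref{red} identifies the limits of collapsing domains and proves theorem \ref{size}. Section \ref{ends} contains the key inequality: an end of any shape repels at least as strongly as a Robin condition with parameter $\pi\al/4$. In section \ref{proof} this inequality, which concerns one eigenfunction at a time, is turned into a bound for the gap. Section \ref{high} deals with $d\ge3$.

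\section{Reduction of dimension. Proof of theorem \ref{size}}\label{red}
Contract $(0,l)$ towards $x_*$ to an interval of length $l'\le l/2$. On this interval $r\ge R(1-l'/l)$, so $V\le Cl'/(R^2l)$ by \eqref{V}. Hence
\begin{equation}\label{L}
c(R^2l)^{1/3}\le L\le l .
\end{equation}

We consider sequences of pairs $(\Om,\al)$ and suppress the index. Let $u_j$ be orthonormal eigenfunctions, $u_1>0$. Put $\nu_j=\lambda_j-k^2$ and $U_j(x,s)=\sqrt R\,u_j(x,Rs)$. The function $U_j$ is defined on $\Om'=\{(x,s):(x,Rs)\in\Om\}$ and is extended by zero. We extend $V$ by $+\infty$.

\begin{prop}\label{lim}
Suppose that $R\to0$ and that $L$ and $1/L$ are bounded. Translate the domains so that $x_*$ is bounded. Then the following holds along a subsequence.

1) $V$ converges locally uniformly to a convex function $V_0$ on a non-empty open interval $I$, and to $+\infty$ outside $\overline I$. The sets $\Om'$ converge locally to a convex domain $\Om_0$, and $kR\to\kappa_0$.

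2) $\nu_j\to\nu_j^0$ for $j\le3$, and $0\le\nu_1^0<\nu_2^0<\nu_3^0<\infty$. The functions $U_j$ converge in $L^2(\R^2)$ to functions $f_j(x)\cos\kappa_0s\in H^1(\Om_0)$, with $f_j=0$ outside $I$.

3) Let $\rho(x)$ be the integral of $\cos^2\kappa_0s$ over the section of $\Om_0$. Then $\int\rho V_0f_j^2<\infty$, and $\int u_i\p_xu_j\,dy\to\rho f_if_j'$ weakly in $L^1$. On $I$ we have
\begin{gather}
-(\rho f_j')'+\rho V_0f_j=\nu_j^0\rho f_j,\label{ode}\\
\rho(f_jf_i'-f_if_j')(x)=(\nu_j^0-\nu_i^0)\int_{-\infty}^x\rho f_if_j .\label{wr}
\end{gather}
If $k\to\infty$, then $\rho$ is constant on $I$.
\end{prop}

\begin{proof}
Statement 1) follows from the selection theorems for convex functions and convex sets. The definition of $L$ ensures that $I\ne\emptyset$ and that $V\ge c|x|$ for large $|x|$.

On a compact part of $I$ we have $r\ge cR$ by concavity, and
\begin{equation}\label{slope}
0\le R-h_\pm\le2(R-r)\le 2R\min(1,V/k^2).
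\end{equation}
By concavity again, $|h_\pm'|\le CR\min(1,k^{-2})$ there. If $k\to\infty$, the sections of $\Om_0$ over $I$ are therefore equal to $(-1,1)$. Otherwise we may assume that $k$ is bounded, and then $\kappa_0=0$.

Apply \eqref{gs} with $\Om$ itself as the strip, so that $\tau n_y=|n_y|$. In both cases, locally uniformly over $I$,
\[
\Psi(x,Rs)\to\cos\kappa_0s,\qquad|\Psi_x|\le Ck\max|h'_\pm|\le CR .
\]
Take $u=R^{-1/2}\varphi(x)\Psi$ with $\varphi\in C_0^\infty(I)$. The second term on the right of \eqref{gs} vanishes. The boundary term is at most $Ck^2\max|h_\pm'|^2\to0$, because $\al\cos^2\kappa\le r\mu$. By the min--max principle, the $\nu_j$ are bounded.

Next, \eqref{gs} gives $\int(\p_xu_j)^2+\int Vu_j^2\le\nu_j$. Also $R^2\int(\p_yu_j)^2\le R^2\lambda_j\le C$. Thus $U_j$ is bounded in $H^1(\Om')$. The sets $\Om'$ are convex and contain discs of a fixed radius, so the Sobolev and Rellich theorems hold uniformly on their bounded parts. Together with the bound for $\int Vu_j^2$, this gives convergence of $U_j$ in $L^2(\R^2)$ to orthonormal functions supported over $I$, and weak convergence of the gradients.

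By \eqref{gam}, the second term on the right of \eqref{gs} is at least $\pi^2/(4R^2)$ times the squared distance from $u_j$ to the functions of the form $\varphi(x)\Psi$. So the limits have the stated form, and the convergence in 3) follows.

To get \eqref{ode}, test the eigenvalue equation with $R^{-1/2}\varphi\Psi$, using the bilinear version of \eqref{gs}. The boundary term tends to zero by the Cauchy--Schwarz inequality. To get \eqref{wr}, pass to the limit in Green's formula
\begin{equation}\label{green}
\int(u_j\p_xu_i-u_i\p_xu_j)(X,y)\,dy=(\lambda_j-\lambda_i)\int_{x<X}u_iu_j .
\end{equation}
If $\nu_i^0=\nu_j^0$ with $i\neq j$, then $f_i$ and $f_j$ solve the same equation and have zero Wronskian. They are then proportional, which contradicts orthonormality.
\end{proof}

\begin{proof}[Proof of theorem \ref{size}]
It suffices to show that any sequence has a subsequence along which $L^2\Gamma$ stays between two positive constants. If $w/D\to0$, rescale to $L=1$. Then $R\to0$ by \eqref{L}, and proposition \ref{lim} applies. If $w/D\ge c$, rescale to $D=1$. Then $c\le L\le1$, and we use ({\it iii}) and the simplicity of the first eigenvalue.
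\end{proof}

\section{An inequality for the ends}\label{ends}
For a domain $G$, let $G^X=G\cap\{x<X\}$. Let $\ga^X$ be the part of the form $\ga_G$ coming from $G^X$ and from $\p G\cap\{x<X\}$.

\begin{prop}\label{cap}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let $k^2=\mu(R,\al)$ and
\begin{equation}\label{beta}
\frac1{\beta'}=\frac4{\pi\al}-c_0\min\Bigl(R,\frac1\al\Bigr).
\end{equation}
Let $G=\{0<x<l,\ -g_-(x)<y<g_+(x)\}$ be a Lipschitz domain. Suppose that each of $g_\pm\le R$ is absolutely continuous, non-decreasing up to some point and non-increasing after it. Let $0<X<l$, and let $m\in C^1[0,X]$ satisfy
\[
0\le m\le\beta',\qquad\omega:=-m'-m^2\ge0 .
\]
Then, for all $u\in H^1(G)$,
\begin{equation}\label{trace}
\ga^X[u]-\int_{G^X}(k^2+\omega)u^2\ge m(X)\int u(X,y)^2dy .
\end{equation}
\end{prop}

\subsection{Reduction to a pointwise inequality}
By scaling, $R=1$. We may assume that $u$ is smooth up to the boundary. We prove \eqref{trace} for the part of $G$ where $y>0$, with no boundary term on the cut $y=0$. The other part is treated in the same way.

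In this section $r(x)=\max_{[0,x]}g_+$ and $p=r'\ge0$. We shall construct a function $B(m,r)$ such that
\[
m\le B\le\al,\qquad B_m\ge1,\qquad B(m,1)=m,
\]
and such that, for $0\le m\le\beta'$, $0<r<1$ and $p\ge0$,
\begin{equation}\label{star}
\mu\bigl(r,\al\sqrt{1+p^2}-Bp\bigr)-pB_r\ge k^2+B^2-m^2B_m .
\end{equation}

Given such a function, put $M(x)=B(m(x),r(x))$ and integrate the inequality
\[
u_x^2\ge(Mu^2)_x-(M'+M^2)u^2 .
\]
The section $x=X$ contributes $M(X)\int u^2dy\ge m(X)\int u^2dy$. On $\p G$ the coefficient $\al$ turns into $\al+Mn_x\ge0$. We keep this term only on the graph of $g_+$, where it is at least $(\al\sqrt{1+p^2}-Mp)u^2dx$.

The vertical sections have length at most $r$. So on each of them the kept term and $\int u_y^2$ together dominate $\mu(r,\al\sqrt{1+p^2}-Mp)\int u^2dy$. Since $M'=pB_r-(m^2+\omega)B_m$ and $B_m\ge1$, inequality \eqref{star} gives \eqref{trace}. On the set $r=1$ we have $p=0$ a.e.\ and $M=m$, so nothing more is needed there.

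Put $\varrho=\sqrt{1-r^2}$, and define $\zeta$ by $k^2=\al/(1+\zeta)$. By \eqref{xi}, $\al\le3\zeta$ and
\begin{equation}\label{mu}
\mu(r,\al z)\ge\frac{\al z}{r(1+\zeta rz)},\qquad0\le z\le1 .
\end{equation}
Note also that $\sqrt{1+p^2}\ge r+\varrho p$.

\subsection{The case $\zeta\ge0.3$}
Let
\[
\psi(r)=\max_{0<b\le1}\frac{b-\varrho}{rb^2}=
\begin{cases}(1-\varrho)/r,&\varrho\ge1/2,\\ 1/(4r\varrho),&\varrho\le1/2.\end{cases}
\]
Then $\int_0^1\psi\,dr=\frac12-\ln\frac43+\frac18\ln3<0.35$. Put
\[
B=\frac m{1-mE(r)},\qquad E(r)=\frac1{\al(1+\zeta)}\int_r^1\psi<\frac{0.27}\al .
\]
If $c_0\le0.003$, then $1/\beta'\ge1.27/\al$, so that $m\le B\le\al$. Also $B_m=B^2/m^2\ge1$, and the right-hand side of \eqref{star} equals $k^2$.

With $b=B/\al$ we have $-B_r=k^2b^2\psi\ge k^2(b-\varrho)_+/r$. The number $z=\min(r,\sqrt{1+p^2}-bp)$ satisfies $z\ge r-(b-\varrho)_+p$. By \eqref{mu}, the first term of \eqref{star} is at least $k^2z/r$. Adding the two estimates, we obtain \eqref{star}.

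\subsection{The case $\zeta<0.3$}
Let
\[
\phi(r)=\frac1r\int_0^r\sqrt{1-t^2}\,dt,\qquad \delta=\phi-\frac\pi4,\qquad
p_1=\frac{1-r}\varrho=\sqrt{\frac{1-r}{1+r}} .
\]
The function $\phi$ decreases from $1$ to $\pi/4$. We have $r|\phi'|=\phi-\varrho$, and $\phi-\varrho\ge1-\phi$ by concavity of the integrand. We claim that
\begin{equation}\label{del}
\delta\le\frac\pi4\cdot\frac{1-r}r,\qquad \delta\le\frac{p_1}3 .
\end{equation}
Both bounds use the estimate
\[
r\delta=\int_r^1\Bigl(\frac\pi4-\sqrt{1-t^2}\Bigr)dt\le(1-r)\Bigl(\frac\pi4-\frac{2\varrho}3\Bigr)\le\frac{3\pi^2}{128}\,p_1 .
\]
It gives the first bound for all $r$, and the second one for $r\ge0.7$. For $r\le0.7$, the inequality $\phi\le1-r^2/6$ gives $3\delta\le0.644-r^2/2$. The function $p_1+r^2/2$ has derivative $r-1/((1+r)\varrho)<0$ and exceeds $0.66$ at $r=0.7$. This proves \eqref{del}.

Put
\[
\e=10^{-4},\qquad\theta=\e\zeta,\qquad b(r)=(1-\theta)\phi(r)+\theta,\qquad B=m\,\frac{b(r)}{b(1)} .
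\]
Since $\theta\ge\e\al/3$, we have $1/(\al b(1))\le4/(\pi\al)-\e/15$. So $\beta'\le\al b(1)$ if $c_0=\e/15$, and then $B\le\al$.

The left-hand side of \eqref{star} is concave in $m$, and the right-hand side is convex. For $m=0$ the inequality is obvious. It remains to check it for $m=\al b(1)$, when $B=\al b$ and
\[
B^2-m^2B_m=\al^2b\,(b-b(1))\le\al^2\phi\delta\le3\al\zeta\phi\delta .
\]
We have
\[
\sqrt{1+p^2}-bp\ge z:=\max\bigl(0,\ 1-bp,\ r-(b-\varrho)p\bigr).
\]
By \eqref{mu}, it suffices to prove that
\begin{equation}\label{F}
F(p):=\frac z{r(1+\zeta rz)}+|b'|p-\frac1{1+\zeta}\ge3\zeta\phi\delta .
\end{equation}
The function $z(p)$ is piecewise linear, with corners at $p_1$ and at $p_2=r/(b-\varrho)$, where it vanishes. The function $F$ is concave on $[0,p_1]$ and on $[p_1,p_2]$, and increases afterwards. So only three points have to be checked.

At $p=0$, by \eqref{del},
\[
F\ge\frac{1-r}{1.3\,r}\ge0.9\,\delta\ge3\zeta\phi\delta .
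\]

At $p_1$ and at $p_2$ we have $z=r-(b-\varrho)p\in[0,r]$. Further, $r|b'|=(1-\theta)(\phi-\varrho)$ and $b-\varrho\le(1+\theta)(\phi-\varrho)$. Hence $|b'|p\ge(1-2\theta)(1-z/r)$, and
\begin{align*}
\frac F\zeta&\ge\frac1{1+\zeta}-\frac{z^2}{1+\zeta rz}-2\e\Bigl(1-\frac zr\Bigr)\\
&\ge(1-z^2)\Bigl(\frac1{1.3(1+0.3z^2)}-2\e\Bigr).
\end{align*}
Thus \eqref{F} follows once we know that
\[
3.9\,(1+0.3z^2)\,\phi\delta\le0.999\,(1-z^2).
\]
If $z\le0.35$, the left-hand side is less than $0.869$, because $\phi\delta\le1-\pi/4$, while the right-hand side exceeds $0.876$. If $z>0.35$, we are at $p_1$, and $3\phi\delta\le bp_1=1-z$ by \eqref{del}. It then suffices that $1.3(1+0.3z^2)\le0.999(1+z)$. This holds at $z=0.35$ and at $z=1$, and hence in between. Proposition \ref{cap} is proved.\qed

\section{Proof of theorem \ref{main}}\label{proof}
\subsection{The stadium}
Apply \eqref{gs} to $S_R$ in the straight strip $|y|<R$, and write $u=\Psi f$. As $R\to0$, we have $\Psi\to1$ and $\tau-y/R\to0$ uniformly. The boundary weight vanishes on the straight sides. Its integral over each semicircle is asymptotic to
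\[
\al R\int_{-\pi/2}^{\pi/2}(1-\sin^2\vartheta)\,d\vartheta=2R\cdot\frac{\pi\al}4 .
\]
Divide the form and the squared norm by $2R$, and suppose that both stay bounded. By the Poincar\'e inequality, $f$ differs by $O(R)$ in mean square from its average over vertical sections of the rectangular part. These averages are bounded in $H^1$. By the Poincar\'e and trace inequalities in a half-disc, the values of $f$ in each half-disc and on its boundary differ by $O(\sqrt R)$ in mean square from the end value of the average.

The min--max principle, with test functions $f=f(x)$ for the upper bound, now shows that $\lambda_j-k^2$ tends to the $j$-th eigenvalue of
\[
\int_0^Df'^2dx+\frac{\pi\al}4\bigl(f(0)^2+f(D)^2\bigr).
\]
Together with \eqref{gam}, this proves 3).

\subsection{Almost extremal domains}
Suppose that 1) or 2) is false. Then there is a sequence with $D=1$ and $\al\to\al_0\in(0,\infty]$ such that
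\begin{equation}\label{contra}
\Gamma(\Om,\al)\le\gamma(\beta,1)+o(R^2),\qquad\beta=\pi\al/4,
\end{equation}
and either $\al_0=\infty$ or $R\to0$. By ({\it ii}) and ({\it iii}), $R\to0$ in both cases. Hence $l\to1$ and $k\to\infty$. The numbers $\beta$ and $\beta'$ both tend to $\beta_0=\pi\al_0/4$. By theorem \ref{size}, $L\ge c$. So proposition \ref{lim} applies, with $I\subset(0,1)$ and constant $\rho$.

We need a slight extension of ({\it i}).

\begin{lem}\label{oned}
Let $|I|\le1$, let $q$ be convex and bounded below on the open interval $I$, and let $\beta_\pm\in[\beta_0,\infty]$. Consider $-d^2/dx^2+q$ on $I$, defined by its form, with parameters $\beta_\pm$ at the ends. Its gap is at least $\gamma(\beta_0,1)$. Equality holds only if $|I|=1$, $q$ is constant and $\beta_\pm=\beta_0$.
\end{lem}

\begin{proof}
The potential $q$ is an increasing limit of continuous convex functions on $\overline I$. A finite excess $\beta_\pm-\beta_0$ is a limit of convex potentials concentrating at the ends, and an infinite excess is a limit of finite ones. The eigenvalues converge in each case. So the gap is at least $\gamma(\beta_0,|I|)$ by ({\it i}), and \eqref{gam} gives the inequality.

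In the case of equality $|I|=1$, and $(q,\beta_\pm)$ minimizes the gap. Let $f_1,f_2$ be the normalized eigenfunctions. Adding linear functions to $q$, we see that $f_2^2-f_1^2$ is orthogonal to $1$ and $x$. The ratio $f_2/f_1$ is strictly monotone. Hence $f_2^2-f_1^2$ is negative between two interior points and positive outside them.

Moving $q$ towards the affine function that agrees with it at these two points decreases the gap, unless $q$ is affine. So $q$ is affine. Since $|f_2/f_1|>1$ at the ends, increasing $1/\beta_\pm$ also decreases the gap. So $\beta_\pm=\beta_0$, and $q$ is constant by ({\it i}).
\end{proof}

We now find the boundary conditions satisfied by the limits $f_j$. Consider the left end of $I$. If it is positive, then $f_j$ vanishes there, because $f_j\cos\kappa_0s\in H^1(\Om_0)$ is zero to the left of it. If $V_0$ is not integrable near this end, then again $f_j$ vanishes there.

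Otherwise the end is $0$, and $f_j\in C^1$ up to it. By \eqref{wr}, all $f_j$ satisfy the same condition $f'(0)=\beta_-f(0)$, where $\beta_-=\infty$ is allowed. For a.e.\ $X$,
\[
\int(u_1\p_xu_1)(X,y)\,dy=\ga^X[u_1]-\lambda_1\int_{\Om^X}u_1^2 .
\]
Apply proposition \ref{cap} with $m=(x+1/\beta')^{-1}$ and pass to the limit:
\[
f_1f_1'(X)\ge\frac{f_1(X)^2}{X+1/\beta_0}-\nu_1^0\int_0^Xf_1^2 .
\]
Hence $\beta_-\ge\beta_0$. The right end is treated in the same way.

Thus the $f_j$ are eigenfunctions of an operator covered by lemma \ref{oned}, and $f_1\ge0$. By \eqref{contra}, we are in the case of equality. So $I=(0,1)$, and $V_0$ is constant. This constant is zero, because $V$ is convex and $V(x_*)=0$. Consequently, $\nu_j^0$ and $f_j$, $j=1,2$, are the first two eigenvalues and eigenfunctions of $(0,1)$ with parameter $\beta_0$. Normalize them in $L^2(0,1)$. By \eqref{slope} and concavity,
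\begin{equation}\label{flat}
|R-h_\pm|+|h_\pm'|=o(R/k^2)\quad\text{locally uniformly in }(0,1).
\end{equation}

The ratio $f_2/f_1$ is monotone and odd about $1/2$, so its modulus exceeds $1$ near the ends. Choose the sign of $f_2$ and fix $x_1\in(0,1/4)$ so that
\begin{equation}\label{x1}
f_j>0,\ f_j'>0\ \text{ on }(0,x_1],\qquad f_2(x_1)>f_1(x_1).
\end{equation}

\subsection{Straightening}
Let $h_\pm^*$ coincide with $h_\pm$ on $[x_1/2,l-x_1/2]$ and continue along supporting lines to $[0,l]$. Put
\[
r^*=\tfrac12(h_+^*+h_-^*),\quad \bar h=\tfrac12(h_+^*-h_-^*),\quad J=r^*/R,\quad V^*=\mu(r^*,\al)-k^2 .
\]
By \eqref{flat},
\[
\eta:=R^{-1}\sup\bigl(|R-h_\pm^*|+|(h^*_\pm)'|\bigr)=o(k^{-2}).
\]
The potential $V^*$ is convex and tends to $0$ uniformly.

The substitution $y=\bar h+J\hat y$ transforms $\Om$ into
\[
G=\{-g_-<\hat y<g_+\},\qquad g_\pm=R-(h_\pm^*-h_\pm)/J .
\]
We have $g_\pm=R$ on $[x_1/2,l-x_1/2]$. On $(0,x_1/2)$ the function $e=h_\pm^*-h_\pm$ is convex, non-negative and vanishes at $x_1/2$. So $-e'\ge e$, and $g_\pm$ is non-decreasing there. Similarly, it is non-increasing near $l$.

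\begin{lem}\label{str}
Let $k^2+\hat\nu_j$ be the eigenvalues of $H=-\Delta+V^*(x)$ in $G$, with Robin parameter $\al$. Then $\hat\nu_j=\nu_j+O(\eta)$ for $j\le3$.
\end{lem}

\begin{proof}
Let $\CE$ be the form \eqref{gs} for $\Om$ in the strip $|y-\bar h|<r^*$. Let $\hat\CE$ be the same form for $G$ in the strip $|\hat y|<R$. We mark the objects related to $G$ by hats. The variable $s=\hat y/R$ is common to both. To $u=\Psi f$ we assign $\hat u=\hat\Psi f$.

Along the curve $\kappa\tan\kappa=t$, the logarithms of $\cos\kappa s$ and $\sin\kappa s$, $0<s\le1$, are $1$-Lipschitz functions of $\ln t$. Moreover,
\[
1-|\tau|=\frac{\sin\kappa(1-|s|)}{\sin\kappa\,\cos\kappa s}.
\]
Therefore $\Psi/\hat\Psi=1+O(\eta)$, the $x$-derivative of this ratio at fixed $s$ is $O(\eta)$, and $|\tau-\hat\tau|\le C\eta(1-|\hat\tau|)$. In particular, the squared norms of $u$ and $\hat u$, and also the second terms in \eqref{gs}, agree up to factors $1+O(\eta)$.

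For the first terms, we have
\[
u_x=(1+O(\eta))\hat u_x+O(\eta)\hat u+O(R\eta)u_y .
\]
Here $R^2\|u_y\|^2\le R^2\ga_\Om[u]\le C(\CE[u]+\|u\|^2)$, since $kR<\pi/2$.

For the boundary terms, let $d\ell$ be the element of length. Then $(1-\tau n_y)d\ell=d\ell\mp\tau|dx|$ on the upper and lower graphs. Since $dy=J\,d\hat y+O(R\eta)dx$,
\[
|d\ell-d\hat\ell|\le C\eta\,(d\hat\ell-|dx|)+C\eta R^2|dx| .
\]
The same bound holds on the vertical ends. Both $d\hat\ell-|dx|$ and $(1-|\hat\tau|)|dx|$ are dominated by $(1-\hat\tau\hat n_y)d\hat\ell$. Also $\al R^2\int_{\p G}\hat u^2\le C(\hat\CE[\hat u]+\|\hat u\|^2)$.

Altogether,
\[
\CE[u]+\|u\|^2=(1+O(\eta))\bigl(\hat\CE[\hat u]+\|\hat u\|^2\bigr).
\]
The numbers $\nu_j$ and $\hat\nu_j$ are the eigenvalues of $\CE+V^*$ and $\hat\CE+V^*$. The lemma follows by the min--max principle.
\end{proof}

\subsection{Comparison with an operator on a segment}\label{comp}
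From now on we write $y$ for $\hat y$. Let $v_1,v_2$ be the normalized eigenfunctions of $H$, and let $\Phi$ be the multiple of $\cos ky$ normalized in $L^2(-R,R)$. In the rectangular part of $G$ the variables separate:
\[
v_j=\chi_j(x)\Phi(y)+v_j^\perp,\qquad-\chi_j''+V^*\chi_j=\hat\nu_j\chi_j .
\]
Each higher Fourier coefficient of $v_j$ solves an equation $a''=Qa$ with $Q\ge cR^{-2}$. So on the sections $x=x_1$ and $x=l-x_1$ the $L^2$-norms of $v_j^\perp$ and $\p_xv_j^\perp$ are exponentially small in $1/R$. We only use that they are $O(R^3)$.

The limits $\nu_1^0,\nu_2^0,\nu_3^0$ are distinct. So the comparison of forms in lemma \ref{str} shows that $\|v_j-\hat u_j\|\to0$, for a suitable choice of signs. Hence $\chi_j\to f_j$ in $L^2$ and, by the equation, in $C^1$.

Let $\psi_j$ solve on $[0,x_1]$ the same equation as $\chi_j$, with
\[
\psi_j'(0)=\beta'\psi_j(0),\qquad\psi_j(x_1)=\chi_j(x_1).
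\]
Then $\psi_j\to f_j$. Put
\[
m_j=\frac{\psi_j'}{\psi_j},\qquad\omega_j=\hat\nu_j-V^*=-m_j'-m_j^2,\qquad
\Delta_j=\frac{\chi_j'(x_1)}{\chi_j(x_1)}-m_j(x_1).
\]
Far enough in the sequence, $\omega_j>0$ and, by \eqref{x1}, $0<m_j\le\beta'$. We claim that
\begin{equation}\label{order}
-O(R^3)\le\Delta_1\le\Delta_2+O(R^3).
\end{equation}

Let $N_j(x)=\int v_j(x,y)^2dy$. By Green's formula and proposition \ref{cap}, for a.e.\ $X\le x_1$ and for $X=x_1$,
\begin{equation}\label{flux}
\int(v_j\p_xv_j)(X,y)\,dy=\ga^X[v_j]-\int_{G^X}(k^2+\omega_j)v_j^2\ge m_j(X)N_j(X).
\end{equation}
At $X=x_1$ this gives the first inequality in \eqref{order}.

The sections of $G$ expand on $(0,x_1)$, so that $N_j'\ge2\int v_j\p_xv_j\,dy\ge2m_jN_j$. Thus $N_j/\psi_j^2$ is non-decreasing, and
\[
N_j\le(1+O(R^3))\,\psi_j^2\quad\text{on }(0,x_1).
\]
Now apply \eqref{green} to $v_1,v_2$, and its one-dimensional version to $\psi_1,\psi_2$. We obtain
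\[
\chi_1(x_1)\chi_2(x_1)(\Delta_1-\Delta_2)=(\hat\nu_2-\hat\nu_1)\Bigl(\int_{G^{x_1}}v_1v_2-\int_0^{x_1}\psi_1\psi_2\Bigr)+O(R^3).
\]
Since $\int v_1v_2\,dy\le\sqrt{N_1N_2}$, the right-hand side is at most $O(R^3)$. This proves \eqref{order}. The numbers $\Delta_j'$, defined at the right end by reflection, satisfy the same inequalities.

Let $T=-d^2/dx^2+V^*$ on $(0,l)$, with parameter $\beta'$ at both ends. Its eigenvalues $\sigma_j$ tend to $\nu_j^0$, and its eigenfunctions tend uniformly to $f_j$, $j=1,2$. Continue $\chi_j$ from $[x_1,l-x_1]$ by $\psi_j$ and by its right-hand counterpart. The result is an eigenfunction of $T+\Delta_j\delta_{x_1}+\Delta_j'\delta_{l-x_1}$, with eigenvalue $\hat\nu_j$. Pairing it with the $j$-th eigenfunction of $T$, we get
\[
\hat\nu_j-\sigma_j=\bigl(f_j(x_1)^2+o(1)\bigr)\Delta_j+\bigl(f_j(x_1)^2+o(1)\bigr)\Delta_j' .
\]
By \eqref{x1}, \eqref{order} and ({\it i}),
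\[
\hat\nu_2-\hat\nu_1\ge\gamma(\beta',l)+c\max(\Delta_1,0)-O(R^3).
\]
Combining this with lemma \ref{str}, \eqref{gam}, \eqref{V} and \eqref{beta}, we find
\[
\Gamma(\Om,\al)\ge\gamma(\beta,1)+c\Bigl(\min\bigl(R,\tfrac1\al\bigr)+(1-l)+\max(\Delta_1,0)\Bigr)-o\Bigl(\frac R\al+R^2\Bigr).
\]
Here $R/\al\le C\min(R,1/\al)$, since $\al_0>0$. So \eqref{contra} forces
\begin{equation}\label{last}
1/\al=o(R^2),\qquad1-l=o(R^2),\qquad\Delta_1\le o(R^2).
\end{equation}

\subsection{End of the proof}
We show that the relations \eqref{last} are incompatible. The reason is that the ends must be curved if $l$ is so close to the diameter.

The horizontal line at height $y$, $|y|<R$, meets $G^{x_1}$ in an interval $(X(y),x_1)$ with $X(y)\le x_1/2$. Take a point $(l,y_0)\in\overline\Om$. Every $(x,y)\in\Om$ lies within distance $1$ of it, and so $x\ge\frac12(y-y_0)^2-(1-l)$. Straightening changes $y$ by $o(R)$. Hence
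\begin{equation}\label{curv}
\int\Phi^2X\,dy\ge\frac12\int\Phi^2(y-y_0)^2dy-o(R^2)\ge cR^2 .
\end{equation}

For $0\le X\le x_1/2$ and $b\ge0$, let $\psi''+\omega_1\psi=0$, $\psi(X)=b$, $\psi'(X)=1$. Put $m(X,b)=\psi'(x_1)/\psi(x_1)$. By \eqref{last}, $\beta_0=\infty$, so $\omega_1\to\pi^2$. Since $x_1<1/4$, the solution $\psi$ is positive on $(X,x_1]$, and $\psi(x_1)$ is comparable to $1+b$. The function $m$ is bounded, and
\[
\p_bm=-\psi(x_1)^{-2},\qquad\p_Xm=(1+\omega_1(X)b^2)\,\psi(x_1)^{-2}.
\]
Therefore
\[
m(X,b)\ge m(0,0)+cX-Cb\ge m_1(x_1)+cX-Cb .
\]

Apply \eqref{gs} to the middle expression in \eqref{flux}, with $j=1$ and the section $x=x_1$. Discard the term with the $y$-derivative, and use
\[
1-\tau n_y\ge\sqrt{1-\tau^2}\,|n_x|\ge\sqrt{1-y^2/R^2}\,|n_x| .
\]
With $b(y)=\al^{-1}(1-y^2/R^2)^{-1/2}$, this gives
\begin{align*}
\int(v_1\p_xv_1)(x_1,y)\,dy&\ge\int\Bigl(\int_{X(y)}^{x_1}\bigl((\p_xv_1)^2-\omega_1v_1^2\bigr)dx+\frac{v_1(X(y),y)^2}{b(y)}\Bigr)dy\\
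&\ge\int m(X(y),b(y))\,v_1(x_1,y)^2dy .
\end{align*}
The last step minimizes on each line, the value at $x_1$ being fixed. Since $\Phi^2\le C/R$, we conclude from \eqref{curv} that
\[
\Delta_1\ge\int\Phi^2\,(cX-Cb)\,dy-O(R^3)\ge cR^2-C/\al-O(R^3).
\]
This contradicts \eqref{last}, and theorem \ref{main} is proved.\qed

\section{The case $d\ge3$: arbitrary potentials and arbitrary gaps}\label{high}
The planar argument rests on the fact that the Robin eigenvalue of an interval decreases as the interval grows. For cross-sections of higher dimension there is no such monotonicity, cf.\ \cite{GS}. As a result, convexity puts no restriction on the effective potential.

\begin{thm}\label{univ}
Let $d\ge3$, $0<\al<\infty$ and $D>0$.

1) Let $q\in C^2[0,D]$, and let $\sigma_j(q)$ be the eigenvalues of $-d^2/dx^2+q$ on $(0,D)$ with parameter $\al$ at both ends. There are convex domains $\Om_\e\subset\R^d$ of diameter $D$ and numbers $\Lambda_\e$ such that
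\[
\lambda_j(\Om_\e,\al)-\Lambda_\e\to\sigma_j(q),\qquad\e\to0,\quad j=1,2,\dots
\]

2) For any numbers $0<g_2<\dots<g_N$ there is a convex domain in $\R^d$ of diameter $D$ with $\lambda_j-\lambda_1=g_j$ for $j=2,\dots,N$.
\end{thm}

In particular, $\inf_\Om\Gamma(\Om,\al)=0$. Since $\Gamma(\Om,0)\ge\pi^2/D^2$ by \cite{PW}, the gap of a convex domain need not increase with $\al$.

\begin{proof}
1) Let $n=d-1\ge2$. For $t=(t_1,t_2)$ with $0<t_1<t_2$, put
\[
P_t=\{z\in(0,\infty)^n:\ t_1<z_1+\dots+z_n<t_2\}.
\]
The ratio of its surface area to its volume is
\[
\varpi(t)=n\,\frac{(n+\sqrt n)t_2^{n-1}-(n-\sqrt n)t_1^{n-1}}{t_2^n-t_1^n}.
\]
Fix $t^0=(\delta,1)$ with $\delta$ small. Then
\[
c_i:=-\p_{t_i}\varpi(t^0)>0,\qquad i=1,2 .
\]
So the ratio decreases when $P_t$ is enlarged on one side, and also when it is reduced on the other.

Take $C\ge\max|q''|$ and put
\[
\varphi_1=\frac{Cx^2}{2\al c_1},\qquad\varphi_2=-\frac{q+Cx^2/2}{\al c_2},\qquad t(x)=t^0+\e\,(\varphi_1,\varphi_2).
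\]
The function $\varphi_1$ is convex and $\varphi_2$ is concave. Therefore the rod
\[
\{(x,y):\ 0<x<D,\ y\in\e P_{t(x)}\}
\]
is convex. Its diameter becomes exactly $D$ after a compression in $x$ by a factor $1-O(\e^2)$. This compression does not affect the estimates below.

Let $P=P_{t^0}$. Map $P$ onto $P_t$ along rays from the origin, changing $\sum z_i$ affinely. The Robin form of $P_t$ with parameter $a$ becomes a form on $H^1(P)$ that depends smoothly on $(t,a)$. At $a=0$ its first eigenvalue is simple and equals zero. So the first eigenvalue $\Lambda(t,a)$, and the eigenfunction $\Psi_{t,a}\in H^1(P)$ with mean $1$, are smooth near $(t^0,0)$. Moreover,
\[
\Lambda(t,0)=0,\qquad\Psi_{t,0}=1,\qquad\p_a\Lambda(t,0)=\varpi(t).
\]
Put $\Lambda_\e=\e^{-2}\Lambda(t^0,\e\al)$. The first eigenvalue of the cross-section at $x$ is
\[
\e^{-2}\Lambda(t(x),\e\al)=\Lambda_\e-\al(c_1\varphi_1+c_2\varphi_2)+O(\e)=\Lambda_\e+q(x)+O(\e).
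\]

Transfer a function $u$ on the rod to a function $U(x,z)$ on $(0,D)\times P$, and divide all integrals by $\e^n|P|$. The Jacobian is then $|P|^{-1}(1+O(\e))$, and $u_x=U_x+O(\e)|\nabla_zU|$. The inclination of the lateral surface multiplies its area by a factor between $1$ and $1+O(\e^4)$. On each section, the transverse form exceeds its first eigenvalue times the squared norm by at least
\[
c\,\e^{-2}\operatorname{dist}_{H^1(P)}^2\bigl(U,\ \R\Psi_{t(x),\e\al}\bigr).
\]

Hence, if $\|u\|^2$ and $\ga[u]-\Lambda_\e\|u\|^2$ are bounded, then $U$ is bounded in $H^1$ and $\nabla_zU\to0$ in $L^2$. Along a subsequence, $U$ converges to a function $f(x)$ in $L^2$ and on the two end faces. The lower limit of $\ga[u]-\Lambda_\e\|u\|^2$ is at least
\[
\int_0^D(f'^2+qf^2)\,dx+\al\bigl(f(0)^2+f(D)^2\bigr).
\]
This value is attained in the limit by $U=f(x)\Psi_{t(x),\e\al}(z)$. The min--max principle gives 1). For $q$ in a compact subset of $C^2$ we may use a single $C$. The convergence is then uniform, and the eigenvalues of $\Om_\e$ depend continuously on $q$.

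2) Put $g_1=0$, and take $0<\delta_0<1$ less than a third of all the differences $g_{j+1}-g_j$. Choose disjoint segments $I_1,\dots,I_N\subset(0,D)$ of a common length $s$, with $3\pi^2/s^2>g_N+2$. Take a smooth $W\ge0$ that vanishes exactly on their union. Take smooth functions $e_j$ equal to $1$ on $I_j$ and to $0$ on the other segments. Put
\[
q_\theta=MW+\sum_{j=2}^N\theta_je_j,\qquad|\theta_j-g_j|\le\delta_0 ,\qquad\theta_1=0 .
\]
As $M\to\infty$, the forms increase to the Dirichlet form on $\bigcup I_j$. So $\sigma_j(q_\theta)\to\pi^2/s^2+\theta_j$ for $j\le N$. The convergence is uniform in $\theta$, by equicontinuity.

Fix a large $M$ and then a small $\e$. By 1), the continuous map $\theta\mapsto(\lambda_j-\lambda_1)_{j=2}^N$ differs from the identity by less than $\delta_0$ in each coordinate, on the whole cube $|\theta_j-g_j|\le\delta_0$. By Brouwer's theorem, it takes the value $(g_2,\dots,g_N)$.
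\end{proof}

\end{document}
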